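\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathbb M}
\def\V{\mathcal V}
\def\p{\partial}
\def\la{\lambda}
\def\La{\Lambda}
\def\k{\kappa}
\def\ep{\epsilon}
\def\om{\omega}
\def\Ric{\mathrm{Ric}}
\def\vol{\mathrm{vol}}
\def\spt{\mathrm{spt}}

\begin{document}

\title[One-forms and Plateau's problem under a lower Ricci bound]
{Poincar\'e inequality for one-forms and Plateau's problem under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed manifold with Ricci curvature and volume bounded below and diameter bounded above. We prove that every $1$-form $\om$ on $N$ lies within $L^q$-distance $C\|d\om\|_{L^q}$ of a closed form, for all $1\le q\le\infty$, with $C$ depending only on these bounds and the dimension. The case $q=2$ gives a uniform spectral gap for the Hodge Laplacian on $1$-forms, which answers a question of Honda and Mondino. From the case $q=1$ we obtain the isoperimetric inequality for area-minimizing hypersurfaces with arbitrary boundary and multiplicity in non-collapsed manifolds with a lower Ricci bound. From the case $q=\infty$ we obtain a quadratic bound for the real filling area of closed curves.
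\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Federer-Fleming \cite{FF}, an area-minimizing integral $n$-current $S$ with compact support in $\R^{n+1}$ satisfies
\begin{equation}\label{FFineq}
\M(S)\le C\,\M(\p S)^{\frac n{n-1}}.
\end{equation}
The linear counterpart of \eqref{FFineq} is the Poincar\'e lemma with estimates: on a ball, a $1$-form $\om$ differs from an exact form by an error controlled by $d\om$ (see \cite{IL}). The two statements are closely related. An oriented hypersurface is a $1$-form with measure coefficients, its boundary is the exterior derivative, and homologous hypersurfaces differ by an exact form. Thus minimizing $\|\om-df\|_{L^1}$ over $f$ is Plateau's problem.

The classical proofs of both statements take cones over a point. On a manifold, Ricci curvature gives no control of such cones, and most known results assume more. Colbois-Courtois \cite{CoCo} bounded the first positive eigenvalue of the Hodge Laplacian from below in terms of diameter, volume and two-sided bounds on sectional curvature (see also \cite{CT}). Honda-Mondino \cite{HM1} obtained such a bound for $1$-forms on four-manifolds with a two-sided bound on Ricci curvature. They asked whether a lower Ricci bound suffices in every dimension; see \cite{HM2} for this problem and related results. On the geometric side, Brendle \cite{Br} proved \eqref{FFineq} for minimal hypersurfaces under nonnegative sectional curvature and Euclidean volume growth. This extends to nonnegative intermediate Ricci curvature (see \cite{KLR} and the references there). Under nonnegative Ricci curvature, Deng \cite{De} recently proved an $L^2$ Michael-Simon inequality, whereas \eqref{FFineq} is an $L^1$ statement.

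Ding \cite{D1} showed how to study area-minimizing hypersurfaces with no assumption on sectional curvature. He passes to a non-collapsed Ricci limit space, writes the hypersurfaces locally as boundaries, and proves by covering arguments that no area is lost in the limit. The singular points are then analyzed on cones, among which the products of $\R^{n-1}$ with a two-dimensional cone need a separate treatment. In \cite{D2} this led to Sobolev and Poincar\'e inequalities on minimal graphs. These works concern the hypersurface away from its boundary. Here we also pass to Ricci limit spaces, to study Plateau's problem when the boundary is present but has vanishingly small mass, and the corresponding problem in every $L^q$.

\begin{theorem}\label{main}
Let $N$ be a closed connected Riemannian manifold of dimension $n+1\ge2$ with
\begin{equation}\label{class}
\Ric\ge-n\k^2,\qquad \mathrm{diam}(N)\le D,\qquad \vol(N)\ge v>0.
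\end{equation}
There is a constant $C=C(n,\k,D,v)$ such that for every $q\in[1,\infty]$ and every smooth $1$-form $\om$ there is a smooth closed $1$-form $\eta$ with
$$\|\om-\eta\|_{L^q(N)}\le C\|d\om\|_{L^q(N)}.$$
\end{theorem}

The case $q=2$ answers the question of Honda-Mondino.

\begin{corollary}\label{gap}
Under the assumptions of Theorem \ref{main}, every positive eigenvalue of the Hodge Laplacian on $1$-forms is at least $c(n,\k,D,v)>0$. If $\dim N\le4$, the same holds for forms of every degree.
\end{corollary}

The volume bound cannot be dropped. On the Berger sphere $S^3$ with Hopf fibers of length $2\pi\ep$, the form dual to the fibers is an eigenform with eigenvalue $4\ep^2$.

Theorem \ref{main} comes from a scale-invariant inequality on small balls (Theorem \ref{local}). For $q=1$ this local inequality yields \eqref{FFineq}. We call a compactly supported integral $n$-current $S$ \emph{area-minimizing} if $\M(S)\le\M(S+\p A)$ for every compactly supported integral $(n+1)$-current $A$.

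\begin{theorem}\label{plateau}
Let $N$ be a complete oriented manifold of dimension $n+1\ge3$ with $\Ric\ge-n\k^2$ and $\vol(B_1(x))\ge v>0$ for all $x\in N$. There are constants $\ep,C>0$ depending only on $n,\k,v$ such that every area-minimizing $S$ with $\M(S)\le\ep$ satisfies
\begin{equation}\label{iso}
\M(S)\le C\,\M(\p S)^{\frac n{n-1}},\qquad \sup_{x\in\spt S}d(x,\spt\,\p S)\le C\,\M(\p S)^{\frac1{n-1}}.
\end{equation}
If $\Ric\ge0$ and $\vol(B_r(x))\ge vr^{n+1}$ for all $x$ and $r$, then \eqref{iso} holds with no restriction on $\M(S)$. In this case, whenever $T$ bounds a compactly supported integral $n$-current, it bounds one of mass at most $C\,\M(T)^{n/(n-1)}$.
\end{theorem}

For $q=\infty$ we get estimates for fillings of curves. Integral fillings of curves were used by Nabutovsky-Rotman \cite{NR} to bound the area of minimal surfaces, and were estimated by Wu-Zhu \cite{WZ} on four-manifolds with two-sided Ricci bounds. Our statement concerns real coefficients.

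\begin{corollary}\label{curves}
Let $N$ be complete of dimension $n+1\ge2$, with $\Ric\ge-n\k^2$ and $\vol(B_1(x))\ge v>0$ for all $x$. There are $r_0,C>0$ depending only on $n,\k,v$ such that every closed Lipschitz curve of length $\ell\le r_0$ bounds a real $2$-current of mass at most $C\ell^2$. If $\Ric\ge0$ and $\vol(B_r(x))\ge vr^{n+1}$ for all $x$ and $r$, this holds for all $\ell$.
\end{corollary}

We outline the proof of Theorem \ref{local}. Suppose that it fails, and pick a ball on which the constant is almost the worst among nearby smaller balls. After scaling, $\om_i$ has distance $1$ from the exact forms on the unit ball, while $d\om_i\to0$. By the choice of the ball, the errors made by local primitives at a scale $\la$ add up to $O(\la)$, even at singular points of the limit. It remains to choose the additive constants of these primitives consistently. By an induction on the volume ratio, we may assume that the inequality is known away from the vertices of a limit cone $\R^k\times C(Y)$. If $\dim Y\ge2$, the constants can be chosen because $H^1(Y;\R)=0$. Otherwise the cone is bi-Lipschitz to $\R^{n+1}$, and we read off the constants by pairing $\om_i$ with forms pulled back by Lipschitz maps of degree one.

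Several devices are borrowed. Lemma \ref{period} is Anderson's covering argument \cite{An}. Induction on the volume ratio was used by Cheeger-Naber \cite{CN2} for their finiteness theorem. \v Cech-de Rham gluing was applied to eigenvalues of forms by McGowan \cite{Mc}. The absorption of the best constant is in the spirit of Simon \cite{Si}. The passage from real to integral hypersurfaces is due to Federer \cite{Fe}. The gluing lemmas are proved in \S3, the local inequality in \S4, and its consequences in \S5 and \S6.

\textbf{Remark.} Near a regular point of a limit space, a local inequality can also be deduced from the bi-Lipschitz charts announced in \cite{O}. We do not use such charts, and they are not available at singular points. Our constants come from compactness and are not explicit. We make no claim on \eqref{FFineq} for minimal hypersurfaces that are not minimizing.

\section{Preliminary}

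We write $m=n+1$ for the dimension, and $b_m$ for the volume of the unit ball in $\R^m$. All manifolds are smooth, complete, connected and without boundary. Balls are open. Given $q\in[1,\infty]$, we write $\|\cdot\|_U$ for the $L^q(U)$-norm and $|(e_j)|_q$ for the $\ell^q$-norm of a finite sequence. We read $1/q$ as $0$ if $q=\infty$. No constant will depend on $q$. For a smooth $1$-form $\om$ and a bounded open set $U$, put
$$E(U)=E_q(\om,U)=\inf_{f\in C^\infty(U)}\|\om-df\|_U.$$
This quantity is monotone in $U$.

Suppose $\Ric\ge-n\k^2$ and $r\le1$. The segment inequality of Cheeger-Colding \cite{CC0} and H\"older's inequality give
\begin{equation}\label{PI}
\|g-\bar g\|_{B_r(x)}\le C(n,\k)\,r\,\|dg\|_{B_{2r}(x)},
\end{equation}
where $\bar g$ is the mean of $g$ on $B_r(x)$. For $q=\infty$ this follows by integrating along geodesics. If also $\vol(B_r(x))\ge v r^m$, then by \cite{MS} every $g\in BV(B_r(x))$ with median zero satisfies
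\begin{equation}\label{SP}
\Big(\int_{B_r(x)}|g|^{\frac m{n}}\Big)^{\frac nm}\le C(n,\k,v)\,|dg|(B_r(x)).
\end{equation}

On a Euclidean ball $B$ of radius $r$, the averaged homotopy operator of \cite{IL} has a kernel bounded by $C(m)|x-y|^{1-m}$. Hence $E(B)\le C(m)r\|d\om\|_B$ for all $q$. By normal coordinates, if $Z$ is a compact subset of a manifold, there is $s_Z>0$ with
\begin{equation}\label{tiny}
E(B_s(y))\le C(m)\,s\,\|d\om\|_{B_{s}(y)}\qquad\text{for all } y\in Z,\ s\le s_Z.
\end{equation}

Now let $(N_i,p_i)$ be $m$-dimensional manifolds with $\Ric\ge-n\k_i^2$, $\k_i\to0$ and $\inf_i\vol(B_1(p_i))>0$. Assume that they converge to $(X,p_\infty)$ in the pointed Gromov-Hausdorff sense. We use the following known facts.

\smallskip
(L1) If $x_i\to x$, then $\vol(B_r(x_i))\to\mathcal H^m(B_r(x))$ for every $r>0$ \cite{Co,CC1}. The ratio $\mathcal H^m(B_r(x))/(b_mr^m)$ is nonincreasing in $r$. We denote its limit as $r\to0$ by $\Theta(x)$.

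\smallskip
(L2) If this ratio is constant in $r$, then $X$ is a metric cone with vertex $x$ \cite{CC0,CC1}. By cone splitting (see \cite{CN1}), we can then write $X=\R^k\times C(Y)$ so that all vertices of $X$ lie in $\R^k\times\{o\}$, where $o$ is the tip of $C(Y)$. Since $X$ has no singularities of codimension one \cite{CC1}, either $k\le m-3$, or $X=\R^{m-2}\times C(S^1_\beta)$ with a circle $S^1_\beta$ of length $2\pi\beta\le2\pi$. The second alternative includes $X=\R^m$.

\smallskip
(L3) If $k\le m-3$, then $Y$ is an $\mathrm{RCD}^*(m-k-2,m-k-1)$ space of diameter at most $\pi$, by \cite{Gi,Ke}. Here $m-k-2>0$, so by \cite{MW} the universal cover of $Y$ exists and has finitely many sheets. Consequently
\begin{equation}\label{H1}
\check H^1(Y;\R)=0.
\end{equation}
Indeed, a real \v Cech $1$-cocycle defines a covering of $Y$. The deck group of a component is a finite subgroup of $\R$, so the covering is trivial.

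\smallskip
(L4) Suppose that $x\in X$ has a neighborhood isometric to an open subset of $\R^m$, and let $x_i\to x$. Then for small $\rho>0$ and large $i$ there are continuous injective maps $h_i:B_\rho(x_i)\to\R^m$ which converge uniformly to an isometry $h$ of $B_\rho(x)$ onto a Euclidean ball. This is the Reifenberg theorem of \cite[Appendix 1]{CC1}; see also the canonical Reifenberg theorem in \cite{CJN}.

\section{Gluing estimates for local primitives}

We first recall why closed forms have primitives on balls of a definite size.

\begin{lemma}\label{period}
For each $v>0$ there is $\La_0=\La_0(m,v)\ge7$ with the following property. If $\Ric\ge-n\La_0^{-2}$ and $\vol(B_r(p))\ge\frac v2b_mr^m$ for $r\le\La_0$, then every closed $1$-form on $B_{\La_0}(p)$ is exact on $B_1(p)$.
\end{lemma}

\begin{proof}
Let $\La_0=7J$ for an integer $J$ to be chosen. The group $\pi_1(B_1(p),p)$ is generated by loops of length at most $3$. Suppose that a closed form has a nonzero period on such a loop $g$. Then $g$ has infinite order in $\pi_1(B_{\La_0}(p),p)$.

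Let $\hat p$ be a lift of $p$ to the universal cover of $B_{\La_0}(p)$. Lift $B_J(p)$ minus the cut locus of $p$ along minimizing geodesics from $\hat p$, and call the resulting set $A$. The sets $g^jA$, $0\le j<J$, are disjoint and have volume $\vol(B_J(p))$. They lie in the relatively compact ball $B_{4J}(\hat p)$. Bishop's inequality gives $J\cdot\frac v2b_mJ^m\le C(m)J^m$, which is false for large $J$.
\end{proof}

The next lemma glues a bounded number of local primitives to a closed form. Given points $x_1,\dots,x_J$ and $\rho>0$, call two indices \emph{adjacent} if the corresponding points have distance less than $10\rho$. A \emph{cocycle} is an antisymmetric family of real numbers $c_{jl}$, indexed by adjacent pairs, such that $c_{jk}+c_{kl}=c_{jl}$ whenever $j,k,l$ are pairwise adjacent.

\begin{lemma}\label{cech}
Suppose $\Ric\ge-n\k^2$, $100\rho\le1$, $\vol(B_\rho(x_j))\ge v\rho^m$ and $E(B_{100\rho}(x_j))<e$ for $1\le j\le J$. Then there is a smooth closed form $\eta$ on $U=\bigcup_jB_{2\rho}(x_j)$ with
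$$\|\om-\eta\|_U\le C(n,\k,v,\rho,J)\,e.$$
Moreover, there are a cocycle $c$ and functions $g_j$ on $B_{2\rho}(x_j)$ such that $\eta=dg_j$, and $g_j-g_l=c_{jl}$ on $B_{2\rho}(x_j)\cap B_{2\rho}(x_l)$.
\end{lemma}

\begin{proof}
Choose $f_j$ with $\|\om-df_j\|_{B_{100\rho}(x_j)}<e$. For adjacent $j<l$, apply \eqref{PI} to $f_j-f_l$ on $B_{40\rho}(x_j)$. This gives antisymmetric constants $c^0_{jl}$ with
\begin{equation}\label{c0}
\|f_j-f_l-c^0_{jl}\|_{B_{30\rho}(x_j)\cup B_{30\rho}(x_l)}\le Ce.
\end{equation}
For pairwise adjacent $j,k,l$, add three of these estimates on $B_\rho(x_j)$ to get $|c^0_{jk}+c^0_{kl}-c^0_{jl}|\le Ce$. There are only finitely many adjacency relations on $J$ indices. So by linear algebra there is a cocycle $c$ with $|c_{jl}-c^0_{jl}|\le Ce$, and \eqref{c0} holds for $c$ as well.

Take a smooth partition of unity $\{\phi_k\}$ on $U$ with $\phi_k=0$ outside $B_{4\rho}(x_k)$ and $|d\phi_k|\le C$. On $B_{2\rho}(x_j)$ put
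$$g_j=\sum_k\phi_k(f_k+c_{jk}).$$
The cocycle identity gives $g_j-g_l=c_{jl}$ on overlaps, so the forms $dg_j$ define a closed form $\eta$ on $U$. Since $\sum_kd\phi_k=0$, on $B_{2\rho}(x_j)$ we have
$$\om-\eta=\sum_k\phi_k(\om-df_k)+\sum_k(f_j-f_k-c_{jk})\,d\phi_k.$$
The estimate now follows from \eqref{c0}.
\end{proof}

The constant in Lemma \ref{cech} deteriorates as $\rho\to0$. We can avoid this if the averages of the local primitives can be prescribed consistently.

\begin{lemma}\label{glue}
Suppose $\Ric\ge-n$ and $\vol(B_r(x))\ge vr^m$ for $x\in B_2(p)$, $r\le1$. Let $K\ge100$ and $0<4K\la\le\frac12$. Let $x_j\in B_2(p)$ be $\frac\la4$-separated points such that the balls $B_\la(x_j)$ cover $B_1(p)$, and put $B_j=B_{4K\la}(x_j)$. Suppose we are given real numbers $F_j$ and functions $a_j$, vanishing outside $B_{K\la}(x_j)$, with
$$\int a_j=1,\qquad |a_j|\le K\la^{-m}.$$
Suppose that for some $\ep\ge0$, whenever $d(x_j,x_l)<3\la$ and $f\in C^\infty(B_j)$,
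\begin{equation}\label{compat}
\Big|\int f(a_j-a_l)-(F_j-F_l)\Big|\le K\la^{1-m/q}\|\om-df\|_{B_j}+\ep.
\end{equation}
Then, with $C=C(m,v,K)$,
$$E(B_1(p))\le C\,|(E(B_j))_j|_q+C\ep/\la.$$
\end{lemma}

\begin{proof}
Choose any $f_j\in C^\infty(B_j)$ with $e_j=\|\om-df_j\|_{B_j}<\infty$, and add constants so that $\int f_ja_j=F_j$. Let $d(x_j,x_l)<3\la$ and $g=f_j-f_l$. By \eqref{compat},
$$\Big|\int ga_l\Big|=\Big|\int f_ja_l-F_l\Big|\le K\la^{1-m/q}e_j+\ep.$$
Let $\bar g$ be the mean of $g$ on $B_{K\la}(x_l)$. Since $B_{2K\la}(x_l)\subset B_j\cap B_l$, inequality \eqref{PI} gives $\|g-\bar g\|_{B_{K\la}(x_l)}\le C\la(e_j+e_l)$. From $\bar g=\int ga_l-\int(g-\bar g)a_l$ and H\"older's inequality we get $|\bar g|\le C\la^{1-m/q}(e_j+e_l)+\ep$. Hence
\begin{equation}\label{diff}
\|f_j-f_l\|_{B_{2\la}(x_l)}\le C\la(e_j+e_l)+C\la^{m/q}\ep.
\end{equation}

Take a smooth partition of unity $\{\phi_l\}$ on $B_1(p)$ with $\phi_l=0$ outside $B_{2\la}(x_l)$ and $|d\phi_l|\le C/\la$. Put $f=\sum_l\phi_lf_l$. On $B_\la(x_j)\cap B_1(p)$,
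$$\om-df=\sum_l\phi_l(\om-df_l)+\sum_l(f_j-f_l)\,d\phi_l,$$
and only indices with $d(x_j,x_l)<3\la$ contribute. By volume comparison, each $j$ has at most $C$ such neighbors, and there are at most $C\la^{-m}$ points in total. Taking the $\ell^q$-norm over $j$ and using \eqref{diff}, we obtain $\|\om-df\|_{B_1(p)}\le C|(e_j)|_q+C\ep/\la$. Finally let $e_j$ tend to $E(B_j)$.
\end{proof}

\section{Convergence to cones and the local inequality}

The aim of this section is the following result.

\begin{theorem}\label{local}
Suppose $\dim N=n+1\ge2$, $\Ric\ge-n\k^2$ and $\vol(B_1(x))\ge v>0$ for all $x\in N$. There are constants $r_0,\La,C>0$ depending only on $n,\k,v$ such that
\begin{equation}\label{loc}
\inf_{f\in C^\infty(B_r(x))}\|\om-df\|_{L^q(B_r(x))}\le Cr\|d\om\|_{L^q(B_{\La r}(x))}
\end{equation}
for all $x\in N$, $0<r\le r_0$, $q\in[1,\infty]$ and all smooth $1$-forms $\om$. If $\Ric\ge0$ and $\vol(B_r(x))\ge vr^{n+1}$ for all $x$ and $r$, then \eqref{loc} holds for all $r>0$.
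\end{theorem}

Fix $v_0\in(0,1]$. Let $\La_0=\La_0(m,v_0)$ be given by Lemma \ref{period}, and put
$$L=1/v_0,\qquad \La=10(\La_0+L).$$
For $v\ge v_0$, we call a sequence of pointed oriented $m$-manifolds $(N_i,p_i)$ \emph{$v$-admissible} if there are $\k_i\ge0$ and $R_i\to\infty$ with
$$\Ric_{N_i}\ge-n\k_i^2,\qquad \k_iR_i\to0,\qquad \liminf_{i\to\infty}\frac{\vol(B_{R_i}(p_i))}{b_mR_i^m}\ge v.$$
For such a sequence and each fixed $R$, the Bishop-Gromov inequality gives
\begin{equation}\label{ahlfors}
(v-o(1))\,b_mr^m\le\vol(B_r(x))\le(1+o(1))\,b_mr^m
\end{equation}
uniformly for $x\in B_R(p_i)$ and $r\le R$. Given exponents $q_i\in[1,\infty]$ and smooth $1$-forms $\om_i$ on $N_i$, define the scale-invariant ratio
$$I_i(x,r)=\frac{E_{q_i}(\om_i,B_r(x))}{r\,\|d\om_i\|_{L^{q_i}(B_{\La r}(x))}},$$
with the convention $0/0=0$. For large $i$, this ratio is finite whenever $x\in B_R(p_i)$ and $r\le1$. Indeed, if the denominator vanishes, so does the numerator, by Lemma \ref{period} and scaling. Consider the statement
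\begin{quote}
$P(v)$: \ for every $v$-admissible sequence and all choices of $q_i$ and $\om_i$, we have $\limsup_{i\to\infty}I_i(p_i,1)<\infty$.
\end{quote}

\begin{proposition}\label{step}
Let $v\in[v_0,1]$. If $P(v')$ holds for every $v'>v$, then $P(v)$ holds.
\end{proposition}

\begin{proof}
Suppose that $I_i(p_i,1)\to\infty$ along a $v$-admissible sequence. On $N_i$, all norms and the quantity $E$ refer to $q_i$ and $\om_i$.

\smallskip
\emph{Step 1. Choice of the ball.} Start from $(x,r)=(p_i,1)$. If there are $y\in B_{2r}(x)$ and $s\le r/2$ with $I_i(y,s)>2I_i(x,r)$, replace $(x,r)$ by $(y,s)$ and repeat. The centers stay in $B_4(p_i)$. At each step the radius is at least halved and the ratio is at least doubled, so by \eqref{tiny} the process stops. Take the last center as the new base point, and rescale so that the last radius is $1$. The new sequence is again $v$-admissible. After multiplying $\om_i$ by a constant, we have numbers $I_i\to\infty$ with
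\begin{equation}\label{norm}
E(B_1(p_i))=1,\qquad \|d\om_i\|_{B_\La(p_i)}=1/I_i\to0,
\end{equation}
and
\begin{equation}\label{small}
E(B_s(y))\le2I_i\,s\,\|d\om_i\|_{B_{\La s}(y)}\qquad\text{for } y\in B_2(p_i),\ s\le\tfrac12.
\end{equation}

\smallskip
\emph{Step 2. The limit space.} Pass to a subsequence converging to $(X,p_\infty)$. By \eqref{ahlfors} and (L1), every ball in $X$ has volume ratio at least $v$. Let
$$\V=\{x\in X:\ \Theta(x)=v\}.$$
At a point of $\V$ the volume ratio is constant, so this point is a cone vertex by (L2).

Let $x\in B_\La(p_\infty)\setminus\V$ and $x_i\to x$. We claim that $\limsup_iI_i(x_i,\rho)<\infty$ for all small $\rho$. Otherwise there are $\rho_j\to0$ for which this fails. By (L1), we can choose $i=i(j)\to\infty$ such that $I_i(x_i,\rho_j)\ge j$ and the volume ratio of $B_{\sqrt{\rho_j}}(x_i)$ tends to $\Theta(x)$. After rescaling distances by $1/\rho_j$, these manifolds form a $\Theta(x)$-admissible sequence, with radii $\rho_j^{-1/2}$ in the role of $R_i$. This contradicts $P(\Theta(x))$, and the claim follows.

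By the claim and \eqref{norm}, $E(B_\rho(x_i))\to0$ for small $\rho$. Now use a finite covering and its Lebesgue number. For each compact set $Z\subset B_\La(p_\infty)\setminus\V$ and all sufficiently small $\rho>0$, we obtain
\begin{equation}\label{good}
E(B_{100\rho}(x_i))\to0\qquad\text{whenever } x_i\to x\in Z.
\end{equation}

Suppose that $\V$ does not meet $Z=\overline{B_{\La_0}(p_\infty)}$. Choose a finite $\rho$-dense subset of $Z$, and approximate it by points of $N_i$. Lemma \ref{cech} and \eqref{good} give closed forms $\eta_i$ on $B_{\La_0}(p_i)$ with $\|\om_i-\eta_i\|_{B_{\La_0}(p_i)}\to0$. By Lemma \ref{period}, $\eta_i$ is exact on $B_1(p_i)$. This contradicts \eqref{norm}. Therefore
$$X=\R^k\times C(Y),\qquad \V\subset\R^k\times\{o\},\qquad d(p_\infty,\R^k\times\{o\})\le\La_0,$$
as in (L2).

\smallskip
\emph{Step 3. Reduction to the choice of averages.} For small $\la>0$, let $\{x_j\}$ be a maximal $\frac\la2$-separated subset of $\overline{B_1(p_\infty)}$, and choose $x_{j,i}\in N_i$ with $x_{j,i}\to x_j$. For large $i$, the points $x_{j,i}$ satisfy the separation and covering conditions of Lemma \ref{glue}. Also, $d(x_{j,i},x_{l,i})<3\la$ implies $d(x_j,x_l)<4\la$. We will prove the following.
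\begin{quote}
$(*)$ There is $K=K(m,v_0)$ such that, for each fixed small $\la$ and all large $i$, there are $a_j$ and $F_j$ on $N_i$ satisfying the hypotheses of Lemma \ref{glue} with $\ep=\ep_i$, where $\ep_i\to0$.
\end{quote}
Let us see that $(*)$ gives a contradiction. The balls $B_{4\La K\la}(x_{j,i})$ lie in $B_\La(p_i)$, and their overlap is bounded in terms of $m$ and $v_0$. So \eqref{small} and \eqref{norm} give
$$\big|\big(E(B_{4K\la}(x_{j,i}))\big)_j\big|_{q_i}\le C\la\,I_i\,\|d\om_i\|_{B_\La(p_i)}=C\la.$$
Lemma \ref{glue} now yields $1\le C\la+C\ep_i/\la$ with $C=C(m,v_0)$. This is impossible if we first fix $\la$ small and then let $i\to\infty$.

It remains to prove $(*)$ for the two alternatives in (L2). Below, $C$ denotes constants depending only on $m$ and $v_0$. We take $K$ larger than all of them.

\smallskip
\emph{Step 4. The case $X=\R^{m-2}\times C(S^1_\beta)$.} Here $\beta\ge v_0$, because $\beta$ is the volume ratio at a vertex. Multiplying the angular coordinate by $1/\beta$ and translating, we get a homeomorphism $\Phi:X\to\R^m$ with $\Phi(p_\infty)=0$ and
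\begin{equation}\label{bilip}
d(x,x')\le|\Phi(x)-\Phi(x')|\le L\,d(x,x').
\end{equation}
There are smooth maps $\Phi_i:N_i\to\R^m$ with $|d\Phi_i|\le C$ that converge to $\Phi$ uniformly on $B_\La(p_i)$. To construct them, let $\iota_i$ be Hausdorff approximations into $X$. For each component $\Phi^a$, take the $L$-Lipschitz function
$$x\mapsto\inf_{y\in B_\La(p_i)}\big(\Phi^a(\iota_i(y))+L\,d(x,y)\big)$$
and smooth it.

Put $U_i=B_{3L}(p_i)$ and $W=\{z\in\R^m:|z|<2L\}$. For large $i$, the set $\Phi_i(\p U_i)$ misses $\overline W$ by \eqref{bilip}. So $\Phi_i|_{U_i}$ has a well-defined degree over $W$. We claim that it is $\pm1$.

Choose a point $x\notin\R^{m-2}\times\{o\}$ with $\Phi(x)\in W$. Take $x_i$, $\rho$, $h_i$, $h$ as in (L4), and translate $h_i$ so that $h_i(x_i)=h(x)$. For large $i$, all preimages of $\Phi(x)$ in $U_i$ lie in $B_{\rho/2}(x_i)$. On the closure of this ball, the difference of $\Phi_i$ and $\Phi\circ h^{-1}\circ h_i$ tends to zero uniformly. On its boundary, both maps stay at a definite distance from $\Phi(x)$. So they have the same degree at $\Phi(x)$. The second map is injective and takes the value $\Phi(x)$, which proves the claim. We orient $N_i$ so that the degree is $1$. For a form with compact support in $W$, we take its pullback on $U_i$ and extend it by zero.

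Let $z_j=\Phi(x_j)$, so that $|z_j|\le L$. Choose a smooth function $\psi$ supported in $\{|z|<\la\}$ with $\int\psi=1$ and $0\le\psi\le C\la^{-m}$. With $dz$ the Euclidean volume form, define
$$\gamma_j=\psi(z-z_j)\,dz,\qquad
\alpha_{jl}=\Big(\int_0^1\psi\big(z-z_j-t(z_l-z_j)\big)\,dt\Big)\,\iota_{z_l-z_j}dz,$$
where $\iota_w$ is contraction with the vector $w$. These forms have compact support in $W$, and $d\alpha_{jl}=\gamma_j-\gamma_l$. Hence $\alpha_{j1}-\alpha_{l1}-\alpha_{jl}$ is closed. Since $H^{m-1}_c(W)=0$, we can write
$$\alpha_{j1}-\alpha_{l1}-\alpha_{jl}=d\sigma_{jl}$$
for smooth $(m-2)$-forms $\sigma_{jl}$ with compact support in $W$. None of these forms depends on $i$. On $N_i$, define $a_j$ and $F_j$ by
$$a_j\,d\vol=\Phi_i^*\gamma_j,\qquad F_j=-\int\om_i\wedge\Phi_i^*\alpha_{j1}.$$
Then $\int a_j=1$ by the degree formula, and $|a_j|\le C\la^{-m}$. By \eqref{bilip}, $a_j$ vanishes outside $B_{2\la}(x_{j,i})$ for large $i$.

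Let $d(x_j,x_l)<4\la$. Then $|\Phi_i^*\alpha_{jl}|\le C\la^{1-m}$, and for large $i$ this form is supported in $B_{(4L+2)\la}(x_{j,i})$. For any smooth $f$ on $B_j=B_{4K\la}(x_{j,i})$, Stokes' theorem gives
$$\int f(a_j-a_l)-(F_j-F_l)=\int(\om_i-df)\wedge\Phi_i^*\alpha_{jl}+\int d\om_i\wedge\Phi_i^*\sigma_{jl}.$$
By H\"older's inequality, the first term on the right is at most $C\la^{1-m/q_i}\|\om_i-df\|_{B_j}$ in absolute value. The second term does not involve $f$. It tends to zero by \eqref{norm}, because $\Phi_i^*\sigma_{jl}$ is bounded independently of $i$ and is supported in $U_i\subset B_\La(p_i)$. This proves $(*)$ in this case.

\smallskip
\emph{Step 5. The case $k\le m-3$.} Write the points of $X$ as $(y,t,\xi)$ with $y\in\R^k$, $t\ge0$, $\xi\in Y$. We may assume that $p_\infty$ has $y=0$, and it has $t\le\La_0$. Put
$$\Omega=\{|y|<3,\ \la/2<t<\La_0+3\},\qquad Z_\la=\overline{B_2(p_\infty)}\cap\{t\ge\la\}.$$
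The closure of $\Omega$ is a compact subset of $B_\La(p_\infty)\setminus\V$. Also $\Omega$ is the product of $Y$ with a convex set, so $\check H^1(\Omega;\R)=0$ by \eqref{H1}.

Choose $\rho<\la/20$ so small that \eqref{good} holds for $Z=\overline\Omega$. Take a finite $\rho$-dense set $\{u_a\}$ in $\overline\Omega$, and points $u_{a,i}\to u_a$. Apply Lemma \ref{cech} to the points $u_{a,i}$. We get closed forms $\eta_i$, functions $g_a$ and a cocycle $c$, the last two also depending on $i$.

For large $i$, two indices $a,b$ are adjacent whenever $B_{4\rho}(u_a)$ and $B_{4\rho}(u_b)$ meet. Hence $c$ is a \v Cech cocycle for the covering of $\Omega$ by the sets $B_{4\rho}(u_a)\cap\Omega$. Its class vanishes, so $c_{ab}=\tau_a-\tau_b$ on overlaps, for locally constant functions $\tau_a$ on these sets. Let $\mathcal A$ be the set of indices with $B_{4\rho}(u_a)\subset\Omega$. For $a\in\mathcal A$ the function $\tau_a$ is constant, since balls are connected. Therefore the functions $g_a-\tau_a$, $a\in\mathcal A$, fit together to a smooth function $f_i^0$ on $\Omega_i=\bigcup_{a\in\mathcal A}B_{2\rho}(u_{a,i})$, and
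\begin{equation}\label{f0}
\|\om_i-df_i^0\|_{\Omega_i}=\|\om_i-\eta_i\|_{\Omega_i}\to0.
\end{equation}
Every point of $Z_\la$ is within $\rho$ of some $u_a$ with $a\in\mathcal A$. It follows that, for large $i$,
\begin{equation}\label{inside}
B_\la(w_i)\subset\Omega_i\qquad\text{if } w_i\to w\in B_{3/2}(p_\infty)\cap\{t\ge3\la\}.
\end{equation}

Let $w_j$ be the point obtained from $x_j$ by increasing $t$ by $3\la$, in an arbitrary direction $\xi$ if $t(x_j)=0$. Choose $w_{j,i}\to w_j$. Let $a_j$ be the characteristic function of $B_{\la/4}(w_{j,i})$ divided by its integral, and put $F_j=\int f_i^0a_j$.

Suppose $d(x_j,x_l)<4\la$, so that $d(w_j,w_l)<10\la$. Then $w_j$ and $w_l$ are joined by a curve of length at most $50\la$ in $\{t\ge3\la\}$. If $t(w_j)\ge13\la$, a minimizing geodesic will do. Otherwise move both points radially to $t=3\la$, and join them first along $\R^k$ and then along $Y$, using $\mathrm{diam}\,Y\le\pi$.

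Place at most $300$ points on this curve, with consecutive distances at most $\la/5$, and approximate them in $N_i$. The balls of radius $\la$ about these points lie in $B_j\cap\Omega_i$ by \eqref{inside}. Apply \eqref{PI} on the balls of radius $\la/2$ to compare the means over consecutive balls of radius $\la/4$. For each smooth $g$ on $B_j\cap\Omega_i$, we get
$$\Big|\int g(a_j-a_l)\Big|\le C\la^{1-m/q_i}\|dg\|_{B_j\cap\Omega_i}.$$
Taking $g=f-f_i^0$ gives
$$\Big|\int f(a_j-a_l)-(F_j-F_l)\Big|\le C\la^{1-m/q_i}\big(\|\om_i-df\|_{B_j}+\|\om_i-df^0_i\|_{\Omega_i}\big).$$
With \eqref{f0}, this proves $(*)$ and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first show that $P(v_0)$ holds. If $P(v)$ holds, so does $P(v')$ for $v'>v$. For $v>1$ there is no $v$-admissible sequence, so $P(v)$ holds trivially. Let $v_*\in[v_0,1]$ be the infimum of all $v\ge v_0$ for which $P(v)$ holds. By Proposition \ref{step}, $P(v_*)$ holds. If $v_*>v_0$, then $P(v_*-1/j)$ fails for all large $j$. Choosing one sufficiently late term from each of the corresponding sequences, we obtain a $v_*$-admissible sequence with $I_j(p_j,1)\to\infty$. This is a contradiction, so $v_*=v_0$.

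Now let $N$ be oriented and satisfy the assumptions of the theorem. By the Bishop-Gromov inequality, there is $v_0=v_0(n,\k,v)\in(0,1]$ such that $\vol(B_s(x))\ge v_0b_ms^m$ for $s\le1$. Take $\La$ as above. If no constants $r_0,C$ worked, there would be manifolds $N_i$ and balls of radii $r_i\to0$ on which \eqref{loc} fails with $C=i$. After rescaling these radii to $1$, the sequence is $v_0$-admissible with $\k_i=\k r_i$ and $R_i=r_i^{-1/2}$. This contradicts $P(v_0)$.

If $N$ is not orientable, let $\tilde N$ be its orientation cover, with deck transformation $\varsigma$. It satisfies the same assumptions. Let $\tilde x$ lie over $x$, and apply \eqref{loc} to the lift of $\om$ on $B_{3r}(\tilde x)$, obtaining a function $f$. If $d(\tilde x,\varsigma\tilde x)\ge2r$, then $B_r(\tilde x)$ projects bijectively onto $B_r(x)$ and $f$ descends. Otherwise the full preimage of $B_r(x)$ lies in $B_{3r}(\tilde x)$, and $\frac12(f+f\circ\varsigma)$ descends. In both cases \eqref{loc} follows, with $3\La$ and $r_0/3$ in place of $\La$ and $r_0$.

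The last assertion of the theorem follows by scaling.
\end{proof}

\section{Eigenvalue estimates and fillings of curves}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{class} and volume comparison, all unit balls in $N$ have volume at least $v'(n,\k,D,v)>0$. Let $r_0$ be given by Theorem \ref{local}, and put $\rho=\min\{r_0,1\}/100$. Choose a maximal $\rho$-separated set $\{x_j\}$ in $N$. Its cardinality is bounded in terms of $n,\k,D,v$, and $E(B_{100\rho}(x_j))\le C\|d\om\|_N$ by \eqref{loc}. If $d\om=0$, take $\eta=\om$. Otherwise Lemma \ref{cech} gives the required form on $U=N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
By the Hodge decomposition, a positive eigenvalue $\mu$ on $1$-forms is either an eigenvalue on functions or has a coexact eigenform $\om$. In the first case we use the bound of Li-Yau \cite{LY}. In the second case $\om$ is $L^2$-orthogonal to all closed forms. So with $\eta$ from Theorem \ref{main},
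$$\|\om\|_{L^2}^2\le\|\om-\eta\|^2_{L^2}\le C^2\|d\om\|_{L^2}^2=C^2\mu\|\om\|_{L^2}^2.$$

Now let $m\le4$. The orientation cover of $N$ has diameter at most $4D$, and eigenforms lift to it. So we may assume that $N$ is oriented. Every positive eigenvalue has a coexact eigenform of some degree $k\le m-1$. The operator $*d$ maps it to a coexact eigenform of degree $m-1-k$ with the same eigenvalue. One of the numbers $k$ and $m-1-k$ is at most $1$, so the first part applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
The curve $\gamma$ lies in a ball $B_\ell(x)$, and $\int_\gamma df=0$ for each smooth $f$ on this ball. By \eqref{loc} with $q=\infty$,
$$\Big|\int_\gamma\om\Big|\le C\ell^2\|d\om\|_{L^\infty(B_{\La\ell}(x))}.$$
So $d\om\mapsto\int_\gamma\om$ is a well-defined linear functional of norm at most $C\ell^2$ on a subspace of the continuous $2$-forms on $\overline{B_{\La\ell}(x)}$. A Hahn-Banach extension of it is a $2$-current with boundary $\gamma$ and mass at most $C\ell^2$.
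\end{proof}

\section{Isoperimetric inequality for area-minimizing hypersurfaces}

Let $N$ be as in Theorem \ref{plateau}. Using the orientation, we identify an $n$-current $S$ of finite mass with a $1$-form with measure coefficients. Its total variation measure is $\|S\|$, and its exterior derivative corresponds to $\pm\p S$. If $u$ is an integer-valued $BV$ function with compact support, then $du$ corresponds to the boundary of an integral $(n+1)$-current.

\begin{lemma}\label{improve}
There are constants $r_1,C_1>0$ depending only on $n,\k,v$ with the following property. For each compactly supported integral $n$-current $S$ and each $0<r\le r_1$, there is an integer-valued $BV$ function $u$ with compact support such that
\begin{equation}\label{imp}
\M(S-du)\le C_1r\,\M(\p S)+C_1r^{-1}\M(S)^{\frac{n+1}n}.
\end{equation}
If $\Ric\ge0$ and $N$ has Euclidean volume growth as in Theorem \ref{plateau}, this holds for all $r>0$.
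\end{lemma}

\begin{proof}
Let $r_1=\min\{r_0,1\}/4$. Choose a maximal $r$-separated set $\{x_j\}$ in $N$, and put $B_j=B_{2r}(x_j)$. Let $S_\delta$ be de Rham regularizations of $S$. They are smooth forms converging weakly to $S$, and regularization commutes with $d$. As $\delta\to0$, the masses of $S_\delta$ and $dS_\delta$ on a compact set are asymptotically bounded by those of $S$ and $\p S$ on any neighborhood of it.

Apply \eqref{loc} with $q=1$ to $S_\delta$ on $B_{4r}(x_j)$, and subtract from the resulting functions their means on $B_j$. By \eqref{PI} and $BV$ compactness, we obtain in the limit $f_j\in BV(B_j)$ with
\begin{equation}\label{fj}
|S-df_j|(B_j)\le Cr\,\|\p S\|(B_{5\La r}(x_j)).
\end{equation}
By Lemma \ref{round} in the appendix, we may assume that $f_j$ is integer-valued. If $|S-df_j|(B_j)\ge\|S\|(B_j)$, replace $f_j$ by $0$. Then \eqref{fj} still holds, only finitely many $f_j$ are nonzero, and $|df_j|(B_j)\le2\|S\|(B_j)$.

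Subtract from $f_j$ an integer median. Since $f_j$ is integer-valued, \eqref{SP} gives
$$\int_{B_j}|f_j|\le\int_{B_j}|f_j|^{\frac{n+1}n}\le C\|S\|(B_j)^{\frac{n+1}n}\le C\,\M(S)^{\frac1n}\|S\|(B_j).$$
Let $\{\phi_j\}$ be a smooth partition of unity with $\spt\,\phi_j\subset B_j$ and $|d\phi_j|\le C/r$. The function $f=\sum_j\phi_jf_j$ has compact support, and
$$S-df=\sum_j\phi_j(S-df_j)-\sum_jf_j\,d\phi_j.$$
The balls $B_{5\La r}(x_j)$ have bounded overlap. Summing the above estimates gives \eqref{imp} with $f$ in place of $u$. By Lemma \ref{round}, it also holds for $u=\lfloor f+t\rfloor$ with a suitable $t\in(0,1)$, and this function has compact support. The last assertion follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plateau}]
Let $S\ne0$, and take $r=2C_1\M(S)^{1/n}$ in Lemma \ref{improve}. This is allowed if $\M(S)\le\ep$ with $\ep$ small, and it is always allowed in the case of nonnegative Ricci curvature and Euclidean volume growth. We get
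\begin{equation}\label{half}
\M(S-du)\le\tfrac12\M(S)+2C_1^2\,\M(S)^{\frac1n}\M(\p S).
\end{equation}
If $S$ is area-minimizing, the left side is at least $\M(S)$. The first inequality in \eqref{iso} follows.

For the second one we use Ding's tube estimate \cite[Lemma 3.1]{D1}. It says that if $\Sigma$ is the support of a stationary rectifiable $n$-varifold in $B_R(x)$, $2t<R$ and $n\k t<1$, then
$$\vol\big(B_t(\Sigma)\cap B_t(x)\big)\le\frac{2t}{1-n\k t}\,\mathcal H^n\big(\Sigma\cap B_{2t}(x)\big).$$
Let $x\in\spt S$ and $2t<d(x,\spt\,\p S)$, with $t\le1$ and $2n\k t\le1$. Away from $\spt\,\p S$, the varifold of $S$ is stationary and has density at least one on its support. Since $B_t(x)\subset B_t(\spt S)$, the tube estimate gives $t^n\le C\,\M(S)$. If $\ep$ is small, this forces $d(x,\spt\,\p S)\le C\,\M(S)^{1/n}$, and the second inequality in \eqref{iso} follows from the first. In the case of nonnegative Ricci curvature and Euclidean volume growth, no restriction on $t$ is needed.

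Finally, in that case let $T\ne0$ be a boundary as in the theorem. Let $\mu$ be the infimum of the masses of its compactly supported integral fillings. If $\mu=0$ there is nothing to prove. Otherwise choose a filling $S$ with $\M(S)\le\frac43\mu$. Then $\M(S-du)\ge\frac34\M(S)$, and \eqref{half} gives $\M(S)^{(n-1)/n}\le8C_1^2\,\M(T)$.
\end{proof}

\section{Appendix}

The following lemma is a form of Federer's observation \cite{Fe} that real and integral minimizers agree in codimension one. We include the proof, using standard facts on $BV$ functions from \cite{AFP}.

\begin{lemma}\label{round}
Let $S$ be an integer rectifiable $n$-current of finite mass in an open subset $U$ of an oriented $(n+1)$-manifold. Let $f\in BV(U)$ and $u_t=\lfloor f+t\rfloor$. Then
$$\int_0^1|S-du_t|(U)\,dt\le|S-df|(U).$$
\end{lemma}

\begin{proof}
By the coarea formula, $u_t$ is of bounded variation for almost every $t$, and $\int_0^1|du_t|(A)\,dt\le|df|(A)$ for every Borel set $A$. Let $\Sigma$ be a countably $n$-rectifiable Borel set which carries $S$ and contains the jump set of $f$. Taking $A=U\setminus\Sigma$ proves the inequality on $U\setminus\Sigma$.

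Orient $\Sigma$ by a unit normal. On $\Sigma$, the measures $S$ and $df$ are multiples of this normal times $\mathcal H^n$. Their densities are an integer $\theta$ and the difference $f^+-f^-$ of the traces of $f$. By Fubini's theorem, for almost every $t$ we have $f^\pm+t\notin\Z$ at $\mathcal H^n$-almost every point of $\Sigma$. For such $t$, the density of $du_t$ on $\Sigma$ is
$$j_t=\lfloor f^++t\rfloor-\lfloor f^-+t\rfloor.$$
At a fixed point of $\Sigma$, the function $t\mapsto j_t$ has mean $f^+-f^-$ on $(0,1)$, and its values lie in a set of two consecutive integers. Since $\theta$ is an integer, $\theta-j_t$ does not change sign. Hence
$$\int_0^1|\theta-j_t|\,dt=|\theta-(f^+-f^-)|.$$
Integrating over $\Sigma$ completes the proof.
\end{proof}

\end{document}
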